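\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbf H}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\q}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fv}{\mathfrak v}

\title{Characterizing symmetric spaces by their smallest Lyapunov exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a closed negatively curved locally symmetric space of dimension at least three, and let $Q$ be the conformal dimension of its sphere at infinity. For a closed negatively curved manifold $Y$ homotopy equivalent to $X$, we consider the supremum over ergodic measures of the ratio of entropy to the smallest positive Lyapunov exponent. We prove that this number is at least $Q$, with equality only if $Y$ is homothetic to $X$. No curvature pinching, dominated splitting or closeness to $X$ is assumed. Consequently a single linear inequality among the exponents of the closed geodesics characterizes $X$, and so does the Lyapunov spectrum of a single measure. The theorem contains both Hamenst\"adt's entropy rigidity theorem and Butler's Lyapunov spectrum rigidity theorem. We deduce it from a smooth rigidity theorem for contact Anosov flows.
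\end{abstract}
\maketitle

\section{Introduction}

Some of the strongest rigidity theorems in negative curvature identify a locally symmetric space as the only case of equality in an inequality valid for all competing metrics. Throughout the paper $X$ is a closed negatively curved locally symmetric space with $\dim X\geq 3$, normalized to have maximal curvature $-1$. Its universal cover $\HH$ is a hyperbolic space over $\mathbb K\in\{\R,\mathbb C,\mathbb H,\mathbb O\}$. The number
\[
Q=\dim X+\dim_{\R}\mathbb K-2
\]
is both the topological entropy of its geodesic flow and the conformal dimension of $\p\HH$ \cite{Pan}. Let $Y$ be a closed negatively curved manifold homotopy equivalent to $X$. Hamenst\"adt \cite{Ham90} proved that if $Y$ has curvature at most $-1$, then its topological entropy is at least $Q$, with equality only if $Y$ is isometric to $X$. Besson, Courtois and Gallot \cite{BCG} proved the same statement with the curvature bound replaced by $\mathrm{vol}(Y)=\mathrm{vol}(X)$.

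We prove a theorem of this kind for Lyapunov exponents. Put $k=\dim Y-1$. For an ergodic invariant probability measure $\nu$ of the geodesic flow $g^t_Y$, let $h_\nu$ be its entropy and let $\la_1(\nu)\leq\dots\leq\la_k(\nu)$ be its \emph{positive} Lyapunov exponents. We write $\la_i(p)$ when $\nu$ is carried by a periodic orbit $p$. For $X$ the list is always $(1,\dots,1,2,\dots,2)$, with $\dim_\R\mathbb K-1$ entries equal to $2$, and its sum is $Q$. Define the \emph{slow dimension} of $Y$ by
\begin{equation}\label{slow}
\q(Y)=\sup_\nu\frac{h_\nu}{\la_1(\nu)}.
\end{equation}
It does not change when the metric is scaled, and $\q(X)=Q$.

\begin{thm}\label{main}
Let $Y$ be a closed negatively curved Riemannian manifold homotopy equivalent to $X$. Then $\q(Y)\geq Q$, and $\q(Y)=Q$ if and only if $Y$ is homothetic to $X$.
\end{thm}

The inequality is a version of the length--area argument behind Pansu's computation of the conformal dimension. The content of the theorem is the case of equality. In the following corollaries $Y$ is as in Theorem \ref{main}.

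Butler \cite[Theorem 1.1]{Bu2} proved that $Y$ is homothetic to $X$ if the spectrum of every periodic orbit is a multiple of the spectrum of $X$; the real hyperbolic case is in \cite{Bu1}. His hypothesis consists of $k-1$ equations for each orbit. One inequality turns out to be enough.

\begin{cor}\label{pinching}
Suppose that every periodic orbit $p$ of $g^t_Y$ satisfies
\begin{equation}\label{trace}
\la_1(p)+\dots+\la_k(p)\leq Q\,\la_1(p).
\end{equation}
Then $Y$ is homothetic to $X$.
\end{cor}

This is a global pinching theorem for the Lyapunov spectrum, with the optimal constant. For a complex hyperbolic surface, for instance, it says that any negatively curved metric that is not locally symmetric has a closed geodesic with $\la_2+\la_3>3\la_1$.

When $X$ has nonconstant curvature and $Y$ is $C^2$ close to $X$, Butler constructed a horizontal measure whose spectrum alone detects $X$ \cite[Theorem 1.5]{Bu2}. Its definition uses a dominated splitting of the unstable bundle, which a general metric need not have. A measure realizing \eqref{slow} plays the same role for every $Y$.

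\begin{cor}\label{onemeasure}
The supremum in \eqref{slow} is attained. If $\nu$ attains it and $\la_1(\nu)+\dots+\la_k(\nu)\leq Q\la_1(\nu)$, then $Y$ is homothetic to $X$. This applies in particular if the spectrum of $\nu$ is a multiple of the spectrum of $X$.
\end{cor}

We also obtain two statements in which no exponent other than the smallest appears. For a nontrivial free homotopy class $\gamma$, let $\Lambda_Y(\gamma)$ be the least modulus of an expanding eigenvalue of the Poincar\'e map of the closed geodesic in that class. Thus $\log\Lambda_X(\gamma)$ is the length of $\gamma$ in $X$.

\begin{cor}\label{schwarz}\leavevmode
\begin{enumerate}
\item If $\la_1(p)\geq 1$ for all periodic orbits $p$, then $h_{\mathrm{top}}(g_Y)\geq Q$, with equality only if $Y$ is isometric to $X$.
\item If $\Lambda_Y(\gamma)\geq\Lambda_X(\gamma)$ for all $\gamma$, then $Y$ is homothetic to $X$.
\end{enumerate}
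\end{cor}

Curvature at most $-1$ implies $\la_1\geq1$. Part (1) is therefore Hamenst\"adt's theorem with the pointwise curvature bound removed.

The closest earlier work is \cite{Bu2}. From it we take the ratio of entropy to exponents as a notion of dimension, the comparison with the Carnot geometry of $\p\HH$, and the plan of differentiating first in horizontal and then in vertical directions. That paper builds on \cite{Ham90,Con}. For rigidity at the conformal dimension in the presence of an upper curvature bound, see \cite{Bou,BK,DK}. Later results on Lyapunov data near locally symmetric metrics include \cite{CNS,BEHLW}. A proof of Katok's entropy conjecture has recently appeared in \cite{OAI}; we do not use it. We retain the assumption on the homotopy type, and so do not settle Conjecture 1.4 of \cite{Bu2}. Nor do we decide whether \eqref{trace} can be replaced by the condition $\la_k\leq2\la_1$ discussed there.

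The method of \cite{Bu2} requires domination and fiber bunching, and the equation $\q(Y)=Q$ gives neither in any evident way. We work instead with the smooth functions on unstable leaves, regarded as continuous functions on the Carnot group $N$ that models the horospheres of $X$. The equation $\q(Y)=Q$ says that these functions miss Sobolev regularity by at most a subexponential factor. A limiting procedure in the spirit of Patterson's construction \cite{Pat}, controlled by an inequality of Lasota--Yorke type \cite{LY}, removes this factor for one nonconstant function. Blowing that function up, we find that all horizontal coordinates of $N$ are smooth on all unstable leaves. The symplectic duals of the corresponding stable coordinates then turn out to be the horizontal derivatives of the orbit equivalence. Finally we differentiate the cross ratio. Its relation with the symplectic form goes back to Otal \cite{Otal} and Hamenst\"adt \cite{Ham99}, and it is used to prove smoothness of conjugacies in \cite{GRH}.

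Section \ref{sec:prelim} fixes notation. In Section \ref{sec:dyn} we state a theorem for Anosov flows and deduce the results above from it. Sections \ref{sec:coord}--\ref{sec:vert} prove that theorem.

\section{Preliminaries}\label{sec:prelim}

Metrics and Anosov flows are $C^\infty$. The letter $C$ denotes a positive constant that may change from line to line.

\subsection{Symmetric spaces}
Let $G$ be the identity component of the isometry group of $\HH$, and let $K$ be the stabilizer of a point $o$. We identify $T^1\HH$ with $G/M$, so that the geodesic flow $g^t$ is right multiplication by a one-parameter group $A=\{a_t\}$ commuting with $M\subset K$. Let $\eta_0,\xi_0\in\p\HH$ be the backward and forward endpoints of $t\mapsto a_to$. Their stabilizers are $MAN$ and $MA\bar N$, with $N$ and $\bar N$ nilpotent.

The Lie algebra of $N$ is $\fl\oplus\fv$, where $\fv=[\fl,\fl]$ is central and has dimension $\dim_\R\mathbb K-1$. Put $l=\dim\fl$. Then $\dim N=k$ and $Q=l+2(k-l)\geq2$. We use two facts from the classification:
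\begin{equation}\label{facts}
2l>k,\qquad\text{and $M$ acts irreducibly on $\fl$.}
\end{equation}
The identity of $N$ is written $0$, and $\pi:N\to\fl$ is the abelianization. We give $N$ its left-invariant Carnot--Carath\'eodory metric $\rho$ and its bi-invariant Haar measure $dn$. We write $|n|=\rho(0,n)$ and $B_r=\{|n|<r\}$. Conjugation by $a_t$ is the dilation $\delta_{e^{-t}}$. It multiplies $\fl$ and $\rho$ by $e^{-t}$, $\fv$ by $e^{-2t}$, and volume by $e^{-Qt}$. An element $s=na_t$ of $NA$ acts on $N$ by
\[
s(n')=n\,\delta_{e^{-t}}(n').
\]
Bars denote the corresponding objects for $\bar N$, on which $a_t$ acts by $\delta_{e^t}$. The charts $n\mapsto gn\xi_0$ and $\bar n\mapsto g\bar n\eta_0$, for $g\in G$, carry the left-invariant distributions defined by $\fl$ and $\bar\fl$ to one $G$-invariant bracket generating distribution $\mathsf H$ on $\p\HH$.

Write $X=\Gamma\backslash\HH$, $\Gamma_0=\Gamma\cap G$ and $\Omega=\Gamma_0\backslash G$. The compact space $\Omega$ projects to $T^1X$. Right multiplication by $a_1$ is ergodic on $\Omega$ \cite{Moore}.

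\subsection{Orbit equivalences}\label{sub:oe}
Let $f^t$ be an Anosov flow on a closed manifold $Z$, with generator $v_f$, strong bundles $E^u,E^s$ and strong foliations $\W^u,\W^s$. We choose a smooth metric on $Z$ for which $\|Df^{-t}|_{E^u}\|$ and $\|Df^t|_{E^s}\|$ are less than $1$ for all $t>0$. The leaves carry the induced metrics $d^u,d^s$. They are smooth and vary continuously in the $C^\infty$ topology on compact sets.

Let $\varphi:T^1X\to Z$ be an orbit equivalence, so that $\varphi(g^tx)=f^{\tau(x,t)}\varphi(x)$. As in \cite{Bu2}, we require the cocycle $\tau$ to be the integral of a positive continuous function along orbits. We also write $\varphi$ for the induced map on $\Omega$, and for the lifts $T^1\HH\to\tilde Z$ and $G\to\tilde Z$ to the corresponding $\Gamma$-cover of $Z$. Each orbit in $\tilde Z$ is labelled by the endpoints $(\eta,\xi)$ of a geodesic of $\HH$. The weak unstable and weak stable leaves are the level sets of $\eta$ and of $\xi$. A strong leaf in $\tilde Z$ meets each orbit of its weak leaf exactly once.

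For $g\in G$ and $n\in N$, let $u_g(n)$ be the point of $\W^u(\varphi g)$ on the orbit of $\varphi(gn)$. These maps descend to homeomorphisms
\[
u_x:N\to\W^u(\varphi x),\qquad x\in\Omega,
\]
with $u_x(0)=\varphi x$; see \cite[Section 6.1]{Bu2}. They depend continuously on $x$. By compactness, they and their inverses are equicontinuous on bounded sets. For $s=na_t$ we have $xsn'=x\,s(n')\,a_t$, and hence
\begin{equation}\label{equiv}
u_x\circ s=f^{-T(x,s)}\circ u_{xs},\qquad u_{xm}(n)=u_x(mnm^{-1})\quad(m\in M).
\end{equation}
Here $T$ is a continuous cocycle on $\Omega\times NA$, and $T(x,na_t)=T(x,n)+\tau(xn,t)$. In the same way we obtain $\bar u_x:\bar N\to\W^s(\varphi x)$.

\subsection{Entropy and exponents}
We define $\q(f)$ by \eqref{slow}, using the exponents of $Df^t|_{E^u}$. For an ergodic measure $\mu$ of $g^t$ on $T^1X$, put
\[
\chi(\mu)=-\lim_{t\to\infty}\frac1t\int\log\big\|Df^{-\tau(x,t)}|_{E^u(\varphi g^tx)}\big\|\,d\mu(x).
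\]
These numbers are bounded below by a positive constant. The orbit equivalence matches $\mu$ with an ergodic measure $\nu$ of $f^t$. With $\bar\tau=\int\tau(\cdot,1)\,d\mu$, we have $\chi(\mu)=\bar\tau\la_1(\nu)$ and, by Abramov's formula, $h_\mu=\bar\tau h_\nu$ \cite[Section 2.4]{Bu2}. Therefore
\begin{equation}\label{qchi}
\q(f)=\sup_\mu\frac{h_\mu}{\chi(\mu)}.
\end{equation}

We use the subadditive variational principle \cite{CFH}. Let $F$ be a continuous map of a compact metric space, and let $\Phi_j$ be positive continuous functions with $\Phi_{i+j}\leq\Phi_i\cdot\Phi_j\circ F^i$. Then
\begin{equation}\label{CFH}
\sup_{\e>0}\,\limsup_{j\to\infty}\frac1j\log\sup_E\sum_{x\in E}\Phi_j(x)=\sup_\mu\Big(h_\mu+\lim_{j\to\infty}\frac1j\int\log\Phi_j\,d\mu\Big),
\end{equation}
where $E$ ranges over $(j,\e)$-separated sets and $\mu$ over invariant probability measures.

We also use Kalinin's approximation theorem \cite[Theorem 1.4]{Kal}, applied to flows as in \cite[Section 3.3]{Bu2}. For a H\"older linear cocycle over a transitive Anosov flow, it says that the Lyapunov spectrum of an ergodic measure is a limit of spectra of periodic orbits.

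\section{The dynamical rigidity theorem}\label{sec:dyn}

The flow $f^t$ is \emph{contact} if it is the Reeb flow of a contact form $\alpha$. Then $\ker\alpha=E^u\oplus E^s$, and $d\alpha$ is an invariant perfect pairing of $E^u$ with $E^s$. In particular $\q(f^{-1})=\q(f)$.

Let $v_X$ generate $g^t$. A \emph{canonical time change} of $g^t$ is a flow generated by $v_X/(c+\theta(v_X))$, where $c>0$ and $\theta$ is a smooth closed $1$-form on $T^1X$ with $c+\theta(v_X)>0$. These are the contact flows that occur in the classification of Benoist, Foulon and Labourie \cite{BFL}.

\begin{thm}\label{core}
Let $f^t$ be an Anosov flow, and let $\varphi$ be an orbit equivalence from the geodesic flow of $X$ to $f^t$.
\begin{enumerate}
\item We have $\q(f)\geq Q$.
\item If $f^t$ is contact, then $\q(f)=Q$ if and only if there is a $C^\infty$ conjugacy from a canonical time change of $g^t$ to $f^t$. The conjugacy may be chosen to agree with $\varphi$ on the space of orbits.
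\end{enumerate}
\end{thm}

By \eqref{qchi}, the slow dimension is invariant under smooth orbit equivalence. This proves the ``if'' part of (2). It also shows, by considering an arbitrary smooth time change of $g^t$, that the contact assumption cannot be dropped.

\begin{proof}[Proof of Theorem \ref{main}]
A homotopy equivalence induces a H\"older orbit equivalence from $g^t$ to $g^t_Y$ that respects free homotopy classes. Thus $\q(Y)\geq Q$. Suppose that equality holds, and let $c,\theta$ be given by Theorem \ref{core}. Since $\pi_1(T^1X)=\Gamma$, the form $\theta$ defines a homomorphism $\kappa:\Gamma\to\R$, and lengths of closed geodesics satisfy $\ell_Y(\gamma)=c\,\ell_X(\gamma)+\kappa(\gamma)$. Replacing $\gamma$ by $\gamma^{-1}$ gives $\kappa=0$. So $\theta$ is exact, and $g^t_Y$ is smoothly conjugate to the geodesic flow of a rescaling of $X$.

By \cite[Theorem 1.3]{BCG} (see also \cite{Ruan} for the Cayley case), a closed negatively curved manifold whose geodesic flow is $C^1$ conjugate to that of a negatively curved locally symmetric space of dimension at least three is isometric to that space. Hence $Y$ is homothetic to $X$. The converse is clear.
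\end{proof}

\begin{proof}[Proof of the corollaries]
By Kalinin's theorem, \eqref{trace} passes from periodic orbits to every ergodic $\nu$. Ruelle's inequality \cite{Rue} then gives $h_\nu\leq\sum_i\la_i(\nu)\leq Q\la_1(\nu)$. So $\q(Y)\leq Q$, which proves Corollary \ref{pinching}.

Extend $\la_1$ to all invariant measures by integration. By subadditivity $-\la_1$ is upper semicontinuous, and so is entropy. The affine function $h_\nu-\q(Y)\la_1(\nu)$ therefore attains its supremum, which is $0$, at an ergodic measure. Applying Ruelle's inequality to any such measure proves Corollary \ref{onemeasure}.

In Corollary \ref{schwarz}(1), Kalinin's theorem gives $\la_1(\nu)\geq1$ for all $\nu$, so that $h_{\mathrm{top}}\geq\q(Y)\geq Q$. Equality makes $Y$ homothetic to $X$, and the entropy fixes the scale. In (2), we apply Kalinin's theorem to the cocycle $Dg_Y^{\tau(x,t)}|_{E^u}$ over $g^t$. It gives $\chi(\mu)\geq1$ for all $\mu$. As $h_\mu\leq Q$, we get $\q(Y)\leq Q$ from \eqref{qchi}.
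\end{proof}

\section{From the smallest exponent to horizontal coordinates}\label{sec:coord}

In this section $f^t$ need not be contact. We prove Theorem \ref{core}(1) together with the following statement.

\begin{prop}\label{coord}
Suppose that $\q(f)=Q$. Then for every $x\in\Omega$ the map
\[
w_x=\pi\circ u_x^{-1}:\W^u(\varphi x)\to\fl
\]
is smooth. Its derivatives of each order are bounded on $u_x(B_1)$ uniformly in $x$, and their values at $\varphi x$ depend continuously on $x$.
\end{prop}

\subsection{Two seminorms}
For $x\in\Omega$, an integer $r\geq1$, and a continuous function $\phi$ on $B_1$, put
\[
\|\phi\|_{r,x}=\max_{1\leq j\leq r}\,\sup_{u_x(B_1)}\big|\nabla^j(\phi\circ u_x^{-1})\big|,\qquad
[\phi]=\inf_{c\in\R}\int_{B_{3/4}}|\phi-c|\,dn.
\]
Here $\nabla$ is the Levi-Civita connection of the leaf, and $\|\phi\|_{r,x}=\infty$ unless $\phi\circ u_x^{-1}$ is $C^r$. The first seminorm is defined by the smooth structure of $Z$, and the second by $N$ alone.

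Fix $r'<1$. By equicontinuity, $\varphi x$ can be joined to any point of $u_x(B_{r'})$ by a chain of boundedly many short leafwise geodesics lying in $u_x(B_1)$. Thus
\begin{equation}\label{osc}
\sup_{B_{r'}}|\phi-\phi(0)|\leq C_{r'}\|\phi\|_{1,x}.
\end{equation}

\begin{lem}\label{compact}
Let $r\geq2$. Suppose that $x_i\to x$, $\phi_i(0)=0$ and $\|\phi_i\|_{r,x_i}\leq C$. Then a subsequence of $\phi_i$ converges locally uniformly on $B_1$ to a function $\phi$ with $\|\phi\|_{r-1,x}\leq C$. The leafwise derivatives of order less than $r$ converge locally uniformly as well.
\end{lem}

\begin{proof}
A large disc of $\W^u(\varphi x)$ admits embeddings into $\W^u(\varphi x_i)$ that converge smoothly to the inclusion. Under these identifications $u_{x_i}\to u_x$ locally uniformly, and every compact subset of $u_x(B_1)$ eventually lies in $u_{x_i}(B_1)$. Now apply \eqref{osc} and the Arzel\`a--Ascoli theorem.
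\end{proof}

\begin{lem}\label{LYlemma}
For $r\geq2$ and $\e>0$ there is $C_{r,\e}$ such that
\begin{equation}\label{interp}
\max_{1\leq j<r}\,\sup_{u_x(B_{1/2})}\big|\nabla^j(\phi\circ u_x^{-1})\big|\leq\e\|\phi\|_{r,x}+C_{r,\e}[\phi].
\end{equation}
There is $r_0\geq3$ such that for every $r\geq r_0$,
\begin{equation}\label{LY}
e\,\|\phi\circ a_1\|_{r,xa_1}\leq\tfrac14\|\phi\|_{r,x}+C_r[\phi].
\end{equation}
The constants do not depend on $x$ or $\phi$.
\end{lem}

\begin{proof}
If \eqref{interp} fails, there are $x_i\to x$ and $\phi_i$ for which the left side is $1$, while $\phi_i(0)=0$, $\|\phi_i\|_{r,x_i}\leq1/\e$ and $[\phi_i]\to0$. The limit given by Lemma \ref{compact} is constant on $B_{3/4}$. This contradicts the convergence of derivatives.

Put $\psi=\phi\circ u_x^{-1}$ and $F=f^{-\tau(x,1)}$. By \eqref{equiv} we have $\phi\circ a_1\circ u_{xa_1}^{-1}=\psi\circ F$, and $F$ maps $u_{xa_1}(B_1)$ into $u_x(B_{1/2})$. The leafwise derivatives of $F$ are uniformly bounded, and $\|DF|_{E^u}\|\leq\vartheta$ for a constant $\vartheta<1$. By the chain rule, $\|\phi\circ a_1\|_{r,xa_1}$ is at most $\vartheta^r\|\phi\|_{r,x}$ plus a constant multiple of the left side of \eqref{interp}. Choose $r_0$ with $e\vartheta^{r_0}\leq1/8$, and then choose $\e$ small.
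\end{proof}

Fix an orthonormal basis $v_1,\dots,v_l$ of $\fl$. For an open set $U\subset N$ define
\[
\E_\e(\phi;U)=\e^{-Q}\sum_i\int_U|\phi(n\exp\e v_i)-\phi(n)|^Q\,dn.
\]
As $\e\to0$, these difference quotients converge in the sense of distributions to the components of the horizontal gradient $\nabla_H\phi$. Since $Q>1$, it follows that $\nabla_H\phi\in L^Q(U)$ whenever $\liminf\E_\e(\phi;U)<\infty$, and that $\nabla_H\phi=0$ if this lower limit is zero. For $\e=e^{-t}/2$ we have $n\exp\e v_i=(na_t)(\exp\frac12v_i)$, so \eqref{osc} gives
\begin{equation}\label{energy}
\E_{e^{-t}/2}(\phi;U)\leq Ce^{Qt}\int_U\|\phi\circ na_t\|_{1,xna_t}^Q\,dn.
\end{equation}

\subsection{The inequality}
Let $P=\sup_\mu(h_\mu-Q\chi(\mu))$, where $\mu$ ranges over the ergodic measures of $g^t$. By \eqref{qchi}, $P<0$ if $\q(f)<Q$, and $P\leq0$ if $\q(f)=Q$.

\begin{lem}\label{pressure}
For $x_0\in\Omega$ and a compact set $U\subset N$,
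\[
\limsup_{t\to\infty}\frac1t\log\Big(e^{Qt}\int_U\big(\operatorname{diam}u_{x_0}(na_t(B_1))\big)^Q\,dn\Big)\leq P,
\]
where diameters are taken in $d^u$.
\end{lem}

\begin{proof}
Choose $R$ so that $u_x(B_1)$ always lies in the closed leafwise ball $\W^u_R(\varphi x)$. For $x\in T^1X$ and $t\geq0$ put
\[
D_t(x)=\max\big\{\|Df^{-\tau(x,t)}|_{E^u(z)}\|:z\in\W^u_R(\varphi g^tx)\big\}.
\]
These functions are continuous and at most $1$. The backward flow contracts unstable leaves, so $D_{t+t'}\leq D_t\cdot D_{t'}\circ g^t$. By \eqref{equiv}, the diameter in the statement is at most $CD_j(x_0n)$, where $j=\lfloor t\rfloor$.

Choose a point of $U$ maximizing $D_j(x_0\,\cdot)$, remove the open ball of radius $e^{-j}$ around it, and repeat. This produces a finite $e^{-j}$-separated set $E\subset U$ with
\[
e^{Qj}\int_UD_j(x_0n)^Q\,dn\leq C\sum_{n\in E}D_j(x_0n)^Q.
\]
For distinct $n,n'\in E$ there is an integer $0\leq i<j$ with $e^i\rho(n,n')\in[e^{-1},1+\operatorname{diam}U]$. Unstable leaves of $g^t$ are injectively immersed. So, by compactness, $x_0E$ is $(j,\e)$-separated in $T^1X$ for some $\e$ independent of $j$.

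We now apply \eqref{CFH} to $g^1$ and $\Phi_j=D_j^Q$. Averaging along the flow and taking ergodic components, we may restrict its right side to ergodic measures $\mu$ of the flow. It remains to see that $\lim t^{-1}\int\log D_t\,d\mu\leq-\chi(\mu)$. Fix $L>0$. Backward images of $\W^u_R$ shrink uniformly to points, so uniform continuity gives
\[
\log D_{jL}(x)\leq C_L+j+\sum_{i=0}^{j-1}\log\big\|Df^{-\tau(g^{iL}x,L)}|_{E^u(\varphi g^{(i+1)L}x)}\big\|.
\]
Integrate, divide by $jL$, and let first $j$ and then $L$ tend to infinity.
\end{proof}

Fix $r\geq r_0$, a point $x_0\in\Omega$, and a nonzero smooth function $\psi$ with compact support on $\W^u(\varphi x_0)$. Put $\phi_0=\psi\circ u_{x_0}$, and for $t\geq0$ put
\[
b(t)=e^{Qt}\int_N\|\phi_0\circ na_t\|^Q_{r+1,x_0na_t}\,dn,\qquad
b_0(t)=e^{Qt}\int_N[\phi_0\circ na_t]^Q\,dn.
\]
The integrands vanish outside a fixed compact set, and $b$ is locally bounded. We have
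\begin{equation}\label{three}
\limsup_{t\to\infty}\frac{\log b_0(t)}t\leq P,\qquad
b(t+1)\leq\tfrac12b(t)+Cb_0(t),\qquad
\liminf_{t\to\infty}b(t)>0.
\end{equation}
The first statement follows from Lemma \ref{pressure}, because $\psi$ is Lipschitz. The second is \eqref{LY} raised to the power $Q$ and integrated. The third follows from \eqref{energy}, because $\phi_0$ is not constant.

If $P<0$, the first two statements force $b(t)\to0$, contradicting the third. This proves Theorem \ref{core}(1).

\subsection{A Sobolev function}
From now on $\q(f)=Q$. By \eqref{three}, $b$ grows subexponentially. We do not yet know that it is bounded, and so cannot conclude that $\phi_0$ is a Sobolev function. We find one among the limits of its rescalings.

\begin{lem}\label{sobolev}
There are $x\in\Omega$ and a function $\phi$ on $B_1$ such that $\|\phi\|_{r,x}\leq1$, $[\phi]>0$ and $\nabla_H\phi\in L^Q(B_{3/4})$.
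\end{lem}

\begin{proof}
Give $C(B_1)$ the topology of locally uniform convergence. Let $\mathcal K$ be the closure in $\Omega\times C(B_1)$ of
\[
\{(x,\phi):\phi(0)=0,\ \|\phi\|_{r+1,x}\leq1\}.
\]
By Lemma \ref{compact}, $\mathcal K$ is compact and its elements satisfy $\|\phi\|_{r,x}\leq1$. The functions $[\phi]$ and $\E_\e(\phi;B_{3/4})$, for $\e<1/4$, are continuous on $\mathcal K$.

For $\sigma>0$ let $I(\sigma)=\int_0^\infty e^{-\sigma t}b(t)\,dt$. By \eqref{three}, this is finite and tends to infinity as $\sigma\to0$. On the set of $s=na_t$ with $t\geq0$, consider the probability measure
\[
I(\sigma)^{-1}e^{(Q-\sigma)t}\,\|\phi_0\circ s\|^Q_{r+1,x_0s}\,dn\,dt.
\]
Let $m_\sigma$ be its image in $\mathcal K$ under the almost everywhere defined map
\[
s\longmapsto\Big(x_0s,\ \frac{\phi_0\circ s-\phi_0(n)}{\|\phi_0\circ s\|_{r+1,x_0s}}\Big).
\]

Multiply the middle inequality of \eqref{three} by $e^{-\sigma t}$ and integrate. This gives
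\begin{equation}\label{nontrivial}
\tfrac12I(\sigma)-\int_0^1b(t)\,dt\leq C\int_0^\infty e^{-\sigma t}b_0(t)\,dt=C\,I(\sigma)\int[\phi]^Q\,dm_\sigma.
\end{equation}
Next let $\e=e^{-t'}/2$ with $t'\geq1$. We have $na_tn'a_{t'}=n\delta_{e^{-t}}(n')a_{t+t'}$. So \eqref{energy} and the right invariance of $dn$ give
\[
e^{Qt}\int_N\E_\e(\phi_0\circ na_t;B_{3/4})\,dn\leq C\,b(t+t').
\]
Consequently
\begin{equation}\label{bounded}
\int\E_\e(\phi;B_{3/4})\,dm_\sigma\leq\frac C{I(\sigma)}\int_0^\infty e^{-\sigma t}b(t+t')\,dt\leq Ce^{\sigma t'},
\end{equation}
with $C$ independent of $\sigma$ and $t'$.

Let $m$ be a weak limit point of $m_\sigma$ as $\sigma\to0$. By \eqref{nontrivial}, $[\phi]>0$ on a set of positive $m$-measure. By \eqref{bounded}, $\int\E_\e(\phi;B_{3/4})\,dm\leq C$ for all small $\e$. Fatou's lemma shows that $\liminf_{\e\to0}\E_\e(\phi;B_{3/4})$ is finite $m$-almost everywhere. Any pair $(x,\phi)$ with both properties will do.
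\end{proof}

\begin{proof}[Proof of Proposition \ref{coord}]
Let $(x,\phi)$ be given by Lemma \ref{sobolev}. The points of $\Omega$ with dense forward $a_1$-orbit form a set of full measure. This set is invariant under right multiplication by $MA\bar N$, so it contains $xn$ for almost every $n\in N$. Since $\phi$ is not constant on $B_{3/4}$, we can choose such an $n\in B_{3/4}$ that is also a Lebesgue point of $\nabla_H\phi$, with $\nabla_H\phi(n)\neq0$. Let $w:N\to\R$ be the homomorphism with this horizontal gradient.

For $j\geq2$ put $y_j=xna_j$ and $\phi_j=e^j(\phi\circ na_j-\phi(n))$. Then $\nabla_H\phi_j\to\nabla_Hw$ in $L^1(B_1)$. By the Poincar\'e inequality on Carnot--Carath\'eodory balls \cite{Jer}, $\phi_j\to w$ in $L^1(B_1)$ modulo constants. In particular $[\phi_j]$ is bounded. Since $\phi_{j+1}=e\,\phi_j\circ a_1$, inequality \eqref{LY} gives
\[
\|\phi_{j+1}\|_{r,y_{j+1}}\leq\tfrac14\|\phi_j\|_{r,y_j}+C.
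\]
So these seminorms are bounded. Every $y\in\Omega$ is the limit of a subsequence of $y_j$, and Lemma \ref{compact} yields
\[
\sup_{y\in\Omega}\|w\|_{r-1,y}<\infty.
\]

The homomorphisms with this property form a nonzero subspace of $\operatorname{Hom}(N,\R)=\fl^*$. It is $M$-invariant by \eqref{equiv}, and hence is all of $\fl^*$ by \eqref{facts}. As $r$ was arbitrary, we obtain the bounds in the proposition. Continuity in $x$ follows from Lemma \ref{compact}. Finally, \eqref{equiv} gives
\begin{equation}\label{wequiv}
w_x\circ f^{-T(x,s)}=\pi(n)+e^{-t}w_{xs},\qquad s=na_t,
\end{equation}
so $w_x$ is smooth on the whole leaf.
\end{proof}

\section{Horizontal differentiability}\label{sec:hor}

For the rest of the paper $f^t$ is contact and $\q(f)=Q$. Proposition \ref{coord} then applies to $f^{-t}$ as well, and gives smooth maps $\bar w_x:\W^s(\varphi x)\to\bar\fl$. Let
\[
A_x:E^u(\varphi x)\to\fl,\qquad\bar A_x:E^s(\varphi x)\to\bar\fl
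\]
be the derivatives of $w_x$ and $\bar w_x$ at $\varphi x$. They are continuous in $x$. By \eqref{wequiv} and its stable counterpart,
\begin{equation}\label{Aequiv}
A_{xa_t}Df^{\tau(x,t)}=e^tA_x,\qquad\bar A_{xa_t}Df^{\tau(x,t)}=e^{-t}\bar A_x.
\end{equation}

\begin{lem}\label{split}
There are linear maps $H_x:\fl\to E^u(\varphi x)$, continuous in $x$, such that $A_xH_x=\mathrm{id}$ and $Df^{\tau(x,t)}H_x=e^tH_{xa_t}$.
\end{lem}

\begin{proof}
Define $L_x:\bar\fl^*\to E^u(\varphi x)$ by $d\alpha(L_x\beta,v)=\beta(\bar A_xv)$ for $v\in E^s(\varphi x)$. By \eqref{Aequiv} we have $Df^{\tau(x,t)}L_x=e^tL_{xa_t}$. Hence the continuous function $x\mapsto A_xL_x$ is invariant under $a_t$. By ergodicity it is a constant linear map $J:\bar\fl^*\to\fl$.

The map $w_x$ is smooth and onto, so by Sard's theorem it has a regular point. By \eqref{wequiv}, $A_y$ is therefore onto for some $y$. The set of such $y$ is open and invariant, hence dense. The same holds for $\bar A_y$. At a point $y$ where both maps are onto, $L_y$ has rank $l$, while $\ker A_y$ has dimension $k-l<l$. Thus $J\neq0$.

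By \eqref{equiv}, $A_{xm}=\operatorname{Ad}(m)^{-1}A_x$, and $L_{xm}$ has the same image as $L_x$. So the image of $J$ is $M$-invariant, and $J$ is invertible by \eqref{facts}. Put $H_x=L_xJ^{-1}$.
\end{proof}

For $v\in\fl$, define a continuous vector field on $\W^u(\varphi x)$ by
\[
\Xi^v_x(u_x(n))=Df^{-T(x,n)}H_{xn}v.
\]
Lemma \ref{split}, equation \eqref{wequiv} and the cocycle identity for $T$ give
\begin{equation}\label{Xi}
Dw_x(\Xi^v_x)=v,\qquad Df^{T(x,s)}\Xi^v_x=e^t\,\Xi^v_{xs}\quad(s=na_t).
\end{equation}

\begin{prop}\label{lipschitz}
For all $x$, $n$ and $v\in\fl$, the curve $\sigma\mapsto u_x(n\exp\sigma v)$ is an integral curve of $\Xi^v_x$. Moreover,
\begin{equation}\label{Lip}
d^u(\varphi x,u_x(n))\leq C|n|,\qquad d^s(\varphi x,\bar u_x(\bar n))\leq C|\bar n|\qquad(|n|,|\bar n|\leq1).
\end{equation}
\end{prop}

\begin{proof}
We may assume that $|v|=1$. The fields $\Xi^v_y$ are uniformly bounded on $u_y(B_1)$, and this set contains a leafwise ball of uniform radius about $\varphi y$. So there is $\e_0>0$ such that every integral curve of $\Xi^v_y$ starting at $\varphi y$ stays in $u_y(B_1)$ for time $\e_0$. By Peano's theorem there is such a curve $c:[0,\e_0]\to\W^u(\varphi x)$ for $y=x$. Put $\gamma=u_x^{-1}\circ c$.

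Given $0\leq\sigma_1<\sigma_2\leq\e_0$, let $s=\gamma(\sigma_1)a_t$, where $e^{-t}=(\sigma_2-\sigma_1)/\e_0$. By \eqref{Xi}, the curve
\[
\sigma\mapsto f^{T(x,s)}c(\sigma_1+e^{-t}\sigma),\qquad0\leq\sigma\leq\e_0,
\]
is an integral curve of $\Xi^v_{xs}$ starting at $\varphi(xs)$. It stays in $u_{xs}(B_1)$, so $\gamma(\sigma_2)\in s(B_1)$. In other words,
\[
\rho(\gamma(\sigma_1),\gamma(\sigma_2))\leq(\sigma_2-\sigma_1)/\e_0.
\]
A Lipschitz curve in $(N,\rho)$ is horizontal, and so is determined by its starting point and its image under $\pi$. By \eqref{Xi}, $\pi(\gamma(\sigma))=\sigma v$. Hence $\gamma(\sigma)=\exp\sigma v$. The first assertion follows by translating with \eqref{equiv} and \eqref{Xi}.

Any $n$ is joined to $0$ by a concatenation of horizontal line segments of total length at most $C|n|$. This gives the first inequality in \eqref{Lip}. The second follows by reversing time.
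\end{proof}

\section{From orbit equivalence to conjugacy}\label{sec:conj}

For $\xi\in\p\HH$, let $v_\xi$ be the unit vector at $o$ pointing to $\xi$. Define $b^s:\tilde Z\to\R$ to be equal to $t$ on $f^t\W^s(\varphi v_\xi)$. Define $b^u$ to be equal to $t$ on $f^t\W^u(\varphi(-v_\eta))$. These functions are continuous, increase at unit speed along the flow, and are constant on strong stable and strong unstable leaves respectively. They retain these properties if we add a continuous function of $\xi$ to $b^s$, or one of $\eta$ to $b^u$. We call this a \emph{change of normalization}.

The difference $F=b^u-b^s$ is a function on the space $\p^2\HH$ of pairs $\eta\neq\xi$. For $\gamma\in\Gamma$, the function $b^u\circ\gamma-b^u$ depends only on $\eta$, and $b^s\circ\gamma-b^s$ only on $\xi$. Denoting them by $\beta^u_\gamma$ and $\beta^s_\gamma$, we have
\begin{equation}\label{Fcocycle}
F(\gamma\eta,\gamma\xi)-F(\eta,\xi)=\beta^u_\gamma(\eta)-\beta^s_\gamma(\xi).
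\end{equation}
The \emph{cross ratio}
\[
S(\eta,\eta';\xi,\xi')=F(\eta,\xi)-F(\eta,\xi')-F(\eta',\xi)+F(\eta',\xi')
\]
is therefore $\Gamma$-invariant. It does not depend on the normalization. A subscript $X$ denotes the same objects for $g^t$. They are smooth, and they satisfy \eqref{Fcocycle} for all isometries of $\HH$.

The cross ratio has the following interpretation. Let $z$ lie on the orbit $(\eta,\xi)$. Let $z^u\in\W^u(z)$ lie on $(\eta,\xi')$, and let $z^s\in\W^s(z)$ lie on $(\eta',\xi)$. Let $y_1\in\W^s(z^u)$ and $y_2\in\W^u(z^s)$ lie on $(\eta',\xi')$. Then
\begin{equation}\label{temporal}
S=b^s(y_1)-b^s(y_2),\qquad\text{so that}\qquad y_1=f^Sy_2.
\end{equation}

\begin{lem}\label{invariant}
The cross ratio $S$ is invariant under $G$.
\end{lem}

\begin{proof}
Suppose that $z^u$ and $z^s$ are within leafwise distance $\e$ of $z$, with $\e$ small. By local product structure, the loop $z,z^u,y_1,y_2,z^s,z$ can be formed from four strong leafwise arcs and one orbit segment, with total length at most $C\e$. The form $\alpha$ vanishes on the four arcs. By \eqref{temporal} and Stokes' theorem, $|S|\leq C\e^2$.

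For $g\in G$ put $S_g(\bar n,n)=S(g\eta_0,g\bar n\eta_0;g\xi_0,gn\xi_0)$. By \eqref{Lip} and the estimate just proved, $|S_g(\bar n,n)|\leq C\max(|\bar n|,|n|)^2$ for small $\bar n$ and $n$, uniformly in $g$. We also have $S_{ga_t}(\bar n,n)=S_g(\delta_{e^t}\bar n,\delta_{e^{-t}}n)$. Choosing $t$ to make the two norms equal, we obtain
\begin{equation}\label{mixed}
|S_g(\bar n,n)|\leq C|\bar n|\,|n|
\end{equation}
for small $\bar n$ and $n$.

Let $\bar V$ and $V$ be smooth local sections of $\mathsf H$, acting on the variables $\eta$ and $\xi$ respectively. The distribution $\bar VVF$ is tensorial in $\bar V$ and $V$. So it defines a distributional field $\Phi$ of bilinear forms on $\mathsf H_\eta\times\mathsf H_\xi$. By \eqref{mixed}, the mixed difference quotients of $F$ along the flows of $\bar V$ and $V$ are locally bounded. Thus $\Phi$ is a locally bounded measurable field. It is $\Gamma$-invariant by \eqref{Fcocycle}.

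Consider the measurable function $g\mapsto(g^*\Phi)_{(\eta_0,\xi_0)}$ on $G$, with values in $\bar\fl^*\otimes\fl^*$. It descends to $\Omega$. It is invariant under right multiplication by $a_t$, which scales $\bar\fl$ and $\fl$ by reciprocal factors. By ergodicity it is almost everywhere constant. Hence $\Phi$ is $G$-invariant.

Fix $h\in G$ and put $F'=F\circ h-F$. Then $\bar VVF'=0$ for all horizontal $\bar V$ and $V$. Taking brackets in each variable, we see that all mixed derivatives of $F'$ vanish. So $F'$ is locally the sum of a function of $\eta$ and a function of $\xi$. Given distinct $\eta,\eta',\xi$, we can join $\eta$ to $\eta'$ by a path avoiding $\xi$. Subdividing the path shows that $F'(\eta,\cdot)-F'(\eta',\cdot)$ is constant near $\xi$. The sphere $\p\HH$ has dimension at least two, so $\p\HH\setminus\{\eta,\eta'\}$ is connected and this function is constant. This says that $S\circ h=S$.
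\end{proof}

\begin{prop}\label{conjugacy}
After a change of normalization, there are $c>0$ and a homomorphism $\kappa:\Gamma\to\R$ such that
\[
F=cF_X,\qquad\beta^s_\gamma=c\,\beta^s_{X,\gamma}+\kappa(\gamma).
\]
\end{prop}

\begin{proof}
By Lemma \ref{invariant}, for each $h\in G$ there are continuous functions $\mathsf a_h,\mathsf b_h$ on $\p\HH$ with
\[
F(h\eta,h\xi)-F(\eta,\xi)=\mathsf a_h(\eta)-\mathsf b_h(\xi).
\]
They are unique up to a common additive constant. If we require $\mathsf b_h(\xi_0)=0$, they depend continuously on $h$. By uniqueness, $\mathsf b_{hh'}-\mathsf b_h\circ h'-\mathsf b_{h'}$ is a constant. These constants form a continuous real $2$-cocycle on $G$. Its restriction to $\Gamma_0$ is a coboundary, since $\beta^s$ satisfies the cocycle identity exactly. Restriction from the continuous real cohomology of $G$ to the cohomology of a cocompact lattice is injective; see \cite{BW}. After adjusting the constants, we may therefore assume that $\mathsf b$, and hence $\mathsf a$, is a continuous cocycle for the action of $G$ on $\p\HH$.

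A change of normalization alters $\mathsf a$ and $\mathsf b$ by arbitrary continuous coboundaries. Averaging over $K$, we may arrange that both vanish on $K$. Since $K$ is transitive on $\p\HH$, the cocycle $\mathsf b$ is then determined by the continuous homomorphism $h\mapsto\mathsf b_h(\xi_0)$ on $MA\bar N$. Every such homomorphism is a multiple of $ma_t\bar n\mapsto t$. So $\mathsf b=c\beta^s_X$, and likewise $\mathsf a=c'\beta^u_X$. Evaluating at $h=a_1$ and $(\eta_0,\xi_0)$ gives $c=c'$. It follows that $F-cF_X$ is $G$-invariant, hence constant, and we absorb the constant into $b^u$.

Comparing \eqref{Fcocycle} for the two flows shows that $\beta^s_\gamma-c\beta^s_{X,\gamma}$ is a constant $\kappa(\gamma)$ for every $\gamma\in\Gamma$. The cocycle identity makes $\kappa$ a homomorphism. The periodic orbit of $f^t$ associated with $\gamma\neq1$ has period $c\,\ell_X(\gamma)+\kappa(\gamma)$. Adding the periods of $\gamma$ and $\gamma^{-1}$ gives $c>0$.
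\end{proof}

\section{Vertical differentiability}\label{sec:vert}

It remains to show that the central coordinates of $N$ are smooth on unstable leaves. The next two lemmas are vacuous when $X$ has constant curvature.

\begin{lem}\label{holder}
There is $0<\omega\leq1$ such that, for $\zeta\in\fv$ with $\|\zeta\|\leq1$,
\[
d^u(\varphi x,u_x(\exp\zeta))\leq C\|\zeta\|^{(1+\omega)/2}.
\]
The same estimate holds for $\bar u_x$.
\end{lem}

\begin{proof}
Let $\psi\in C^\infty(Z)$, and put $\phi_{x,j}=e^j(\psi\circ u_x\circ a_j-\psi(\varphi x))$. By Proposition \ref{lipschitz}, the horizontal derivatives of $\psi\circ u_x$ are jointly continuous in $(x,n)$. Hence $\phi_{x,j}$ converges to the homomorphism $\phi_{x,\infty}=d\psi\circ H_x\circ\pi$, uniformly on $B_1$ and in $x$. By \eqref{LY} and Proposition \ref{coord}, the seminorms $\|\phi_{x,j}-\phi_{x,\infty}\|_{r_0,xa_j}$ are bounded. By \eqref{interp}, the leafwise derivative of this difference at $\varphi(xa_j)$ tends to zero uniformly.

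The leafwise derivative of $\phi_{x,\infty}$ at that point vanishes on $\ker A_{xa_j}$. Letting $\psi$ run through the coordinates of an embedding of $Z$, we conclude that
\[
e^j\big\|Df^{-\tau(x,j)}|_{\ker A_{xa_j}}\big\|\to0
\]
uniformly in $x$. The bundle $\ker A$ is invariant. So submultiplicativity improves this to a bound $\|Df^{-\tau(x,t)}|_{\ker A_{xa_t}}\|\leq Ce^{-(1+\omega)t}$.

Write $\zeta=e^{-2t}\zeta'$ with $\|\zeta'\|=1$, and put $y=xa_t$. By Lemma \ref{split}, $w_y$ is a submersion, uniformly on bounded sets. Boundedly many submersion charts cover the arc $u_y(\exp([0,1]\zeta'))$. So its endpoints are joined by a path of bounded length in the fiber $w_y^{-1}(0)$. By \eqref{wequiv} and the bound above, the image of this path under $f^{-\tau(x,t)}$ has length at most $Ce^{-(1+\omega)t}$. It joins $\varphi x$ to $u_x(\exp\zeta)$.
\end{proof}

For $\bar\zeta\in\bar\fv$ put
\[
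p_{\bar\zeta}(n)=\frac d{d\sigma}\Big|_{\sigma=0}S_X\big(\eta_0,\exp(\sigma\bar\zeta)\eta_0;\xi_0,n\xi_0\big).
\]
This function is smooth on $N$ and homogeneous of degree two under dilations. In exponential coordinates it is therefore a linear form on $\fv$ plus a quadratic form on $\fl$. The mixed Hessian of $S_X$ at $(0,0)$ is, up to sign, the symplectic pairing between the stable and unstable bundles of $g^t$. That pairing is nondegenerate and $A$-invariant, so it is nondegenerate on $\bar\fv\times\fv$. Hence $\pi$, together with the $p_{\bar\zeta}$ for $\bar\zeta$ in a basis, is a system of smooth coordinates on $N$.

\begin{lem}\label{vertical}
The functions $p_{\bar\zeta}\circ u_x^{-1}$ are smooth on a leafwise ball of fixed radius about $\varphi x$, with derivatives of each order bounded uniformly in $x$.
\end{lem}

\begin{proof}
We work in $\tilde Z$, with $n$ in a small fixed ball and $\sigma>0$ small. In the notation of \eqref{temporal}, take $z=\varphi x$, $z^u=u_x(n)$ and $z^s=\bar u_x(\exp\sigma\bar\zeta)$. By Proposition \ref{conjugacy},
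\[
S=c\,\sigma p_{\bar\zeta}(n)+O(\sigma^2).
\]
Define $\bar n'$ by $n\bar n'\eta_0=\exp(\sigma\bar\zeta)\eta_0$, so that $y_1=f^{-T(x,n)}\bar u_{xn}(\bar n')$. The element $\bar n'$ is smooth in $(n,\sigma)$ and trivial at $\sigma=0$. Its horizontal and central coordinates are therefore $O(\sigma)$. By \eqref{Lip} and Lemma \ref{holder},
\[
d^s(z^u,y_1)\leq C\sigma^{(1+\omega)/2}.
\]

Let $\Pi$ be the nearest point projection onto the local unstable plaque of $z^s$. Let $\psi_\sigma(z^u)$ be the integral of $\alpha$ along the short geodesic from $\Pi z^u$ to $z^u$. Then $\psi_\sigma$ is smooth on a fixed ball in $\W^u(z)$, and its $C^r$ norms are bounded independently of $x$ and $\sigma$. Consider the loop $\Pi z^u,z^u,y_1,y_2,\Pi z^u$, formed from this geodesic, a stable arc, an orbit segment and an unstable arc. It has length $O(\sigma^{(1+\omega)/2})$, and the integral of $\alpha$ around it is $\psi_\sigma(z^u)-S$. By Stokes' theorem,
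\[
\big\|\sigma^{-1}\psi_\sigma-c\,p_{\bar\zeta}\circ u_x^{-1}\big\|_{C^0}\leq C\sigma^\omega,\qquad
\big\|\sigma^{-1}\psi_\sigma\big\|_{C^r}\leq C_r\sigma^{-1}.
\]

Take $\sigma=2^{-j}$. By the interpolation inequality between $C^0$ and $C^r$, the differences of consecutive terms have $C^i$ norm at most $C_{r}\,2^{-j(\omega(1-i/r)-i/r)}$. For given $i$ and large $r$ this is summable. So the sequence converges in $C^i$ for every $i$, uniformly in $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}(2)]
By Proposition \ref{coord}, Lemma \ref{vertical} and \eqref{equiv}, the homeomorphisms $u_x^{-1}$ are smooth, with uniform bounds near $\varphi x$. The same is true of $\bar u_x^{-1}$. By the Arzel\`a--Ascoli theorem, their derivatives at $\varphi x$ are continuous in $x$. Consider the absolute Jacobian at $\varphi x$ of
\[
D(u_x^{-1})\oplus D(\bar u_x^{-1}):E^u\oplus E^s\to T_0N\oplus T_0\bar N,
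\]
with respect to $|(d\alpha)^k|$ and Haar measure. It is continuous and $a_t$-invariant, hence constant. As in Lemma \ref{split}, Sard's theorem shows that each summand is invertible on an open dense subset of $\Omega$. So the constant is nonzero, and $u_x$ and $\bar u_x$ are diffeomorphisms.

Journ\'e's lemma \cite{J} states that a map which is uniformly smooth along two transverse foliations with uniformly smooth leaves is smooth. The map $\xi:\tilde Z\to\p\HH$ is constant on weak stable leaves and, by what we have just proved, locally uniformly smooth along $\W^u$. So $\xi$ is smooth, and likewise $\eta$. The function $b^s$ is smooth along weak stable leaves. Along $\W^u$ it differs from $-cF_X(\eta,\xi)$ by a constant, so it too is smooth. Now $D\xi$ is invertible on $E^u$ and vanishes on $E^s\oplus\R v_f$, the symmetric statement holds for $D\eta$, and $v_fb^s=1$. Hence
\[
(\eta,\xi,b^s):\tilde Z\to\p^2\HH\times\R
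\]
is a diffeomorphism. It takes $f^t$ to translation in the last coordinate.

Finally put $h=b^s\circ\varphi-c\,b^s_X$ on $T^1\HH$. By Proposition \ref{conjugacy}, $h\circ\gamma=h+\kappa(\gamma)$. The derivative $v_Xh$ is continuous, and $c+v_Xh>0$. Smoothing in flow boxes and using a partition of unity on $T^1X$, we obtain a smooth function $\hat h$ with the same two properties. The closed form $\theta=d\hat h$ descends to $T^1X$. Let $\hat\varphi(v)$ be the point on the orbit of $\varphi(v)$ at which $b^s=c\,b^s_X(v)+\hat h(v)$. Then $\hat\varphi$ is a $\Gamma$-equivariant diffeomorphism, and it takes $v_X/(c+\theta(v_X))$ to $v_f$. It descends to the required conjugacy.
\end{proof}

\end{document}
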